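\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,hmargin=2.45cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Real zeroes of random polynomial systems\\
\large Wronskians, fewnomials, and anti-concentration on the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
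We show that $d$ independent random polynomials in $d$ variables, of degree $n$ in each variable, have on average at most $(\log n)^{O(d^2)}$ non-degenerate common real zeroes, whatever the laws of their i.i.d., or merely exchangeable, coefficients. All moments obey the corresponding bound. Up to the power of the logarithm, this answers Shepp's question in every dimension. In place of Descartes' rule of signs, we use a procedure that replaces the equations by fewnomials, together with a small-ball estimate for permuted polynomials that holds at every point of $(0,1)$.
\end{abstract}

\section{The result on the expected number of real solutions}

Shepp asked whether a polynomial of degree $n$ with i.i.d.\ coefficients always has $O(\log n)$ real zeroes on average. S\"oze obtained the bound $C\log^4n$ in~\cite{S1}, and then $C\log n$, for the non-zero roots and all exchangeable coefficients, in~\cite{S2}. Here we consider the same question for systems of equations. A generic system in our setting has $d!\,n^d$ complex solutions, and we will see that the symmetry of the law alone forces all but polylogarithmically many of them to be non-real.

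Let $I=\{0,1,\ldots,n\}^d$. For an open set $R\subseteq\bR^d$, we denote by $N(R;f_1,\ldots,f_d)$ the number of common zeroes of $f_1,\ldots,f_d$ in $R$ that are \emph{non-degenerate}, that is, have non-zero Jacobian. When $R=\bR^d$, we omit it.

\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $v_{i,\al}$, $1\le i\le d$, $\al\in I$, be arbitrary real numbers. Let $\pi_1,\ldots,\pi_d$ be independent uniform random permutations of $I$, and put $F_i(x)=\sum_{\al\in I}v_{i,\pi_i(\al)}x^\al$. Then, with a numerical constant $b$,
\[
\bE[N(F_1,\ldots,F_d)]\le C(d)\,(\log n)^{bd^2},
\]
and, for every $A>0$,
\begin{equation}\label{eq:tail}
\bP\{N(F_1,\ldots,F_d)>t\}\le C(d,A)\,t^{-A},\qquad t\ge(\log n)^{bd^2}.
\end{equation}
The same holds if some of the $F_i$ are replaced by non-random polynomials of any degree with at most $\kappa$ monomials. The constants $C$ then also depend on $\kappa$.
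\end{theorem}

\begin{corollary}
Let $F_i=\sum_{\al\in I}\lambda_{i,\al}x^\al$ be independent random polynomials, each having exchangeable {\rm(}for instance, i.i.d.{\rm)} real coefficients.
\begin{enumerate}
\item For every $p\ge1$, we have $\bE[N(F_1,\ldots,F_d)^p]^{1/p}\le C(d,p)(\log n)^{bd^2}$.
\item For $r<d$, consider the set of $x\in\bR^d$ where $F_1,\ldots,F_r$ vanish and have independent gradients. Its expected $(d-r)$-dimensional volume, in the metric of the real projective space, is at most $C(d)(\log n)^{bd^2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Given the multi-sets of coefficients, we are in the setting of Theorem~\ref{thm:main}. Integrating~\eqref{eq:tail} gives the first part. By Crofton's formula, the volume in the second part is a constant multiple of the mean number of transversal intersections with $d-r$ random hyperplanes. Apply the theorem with $\kappa=d+1$.
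\end{proof}

No moments, densities or sign symmetry are assumed, and the laws may vary with $i$ and $n$. For standard Gaussian coefficients, the formula of Edelman and Kostlan~\cite[Section~7]{EK} factors into $d$ copies of Kac's integral and gives a mean of order $(\log n)^d$. So a power of the logarithm is necessary. Our power is not claimed to be sharp: we expect the right one to be $d$, but do not prove this.

To our knowledge, distribution-free bounds of this kind were known only in one variable; see~\cite{S1,S2} and, for zeroes of derivatives,~\cite{DNPTV}. For Kac systems with sufficiently regular coefficients, Tonelli-Cueto and Tsigaridas~\cite{TT} bound the moments of the number of real zeroes by means of condition numbers and low-degree approximation. We also use low-degree approximation, but our systems may be arbitrarily ill-conditioned. The proof in~\cite{S2} rests on Descartes' rule. Its substitutes in several variables (see~\cite{Kh} and the recent~\cite{Bihan}) are designed for few monomials, while we have $(n+1)^d$ of them.

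\medskip
The proof uses three lemmas. The first is an anti-concentration bound. Call a list of real numbers \emph{$\tau$-spread} if one of its entries differs by at least $\tau$ from at least a quarter of the entries.

\begin{lemma}\label{lem:small}
Let $\ell$ be a sufficiently large integer, $1\le k\le\ell^{1/25}$ and $\tau>0$. Let $Y_1,\ldots,Y_{2k}$ be independent random polynomials in one variable. Suppose that the coefficient sequence of each $Y_j$ is a uniform permutation of a $\tau$-spread list of length between $\ell$ and $2\ell$. Then, for all $z\in(0,1)$ and $t\in\bR$,
\[
\bP\Bigl\{\Bigl|\sum_{j=1}^{2k}Y_j(z)-t\Bigr|\le\tau\,\bigl(z(1-z)\bigr)^{3\ell}\Bigr\}\le\ell^{-k/50}.
\]
\end{lemma}

The other two lemmas allow us to simplify an equation. A family of functions on $(0,1)^d$ has \emph{type $(k,D)$} if there are $k$ monomials $x^{\al_1},\ldots,x^{\al_k}$, of any degrees, such that each member has the form
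\[
\prod_{j=1}^d(1-x_j^2)^{-1}\sum_{l=1}^kx^{\al_l}P_l(x),\qquad \deg P_l\le D.
\]
A \emph{$(k,D,q)$-region} is a subset of $(0,1)^d$ given by at most $q$ inequalities $\rho>0$, where each $\rho$, taken separately, has type $(k,D)$.

\begin{lemma}\label{lem:replace}
Let the non-random functions $f=(f_1,\ldots,f_{d-1})$ and $\psi_1,\ldots,\psi_r$ form a family of type $(k,D)$. Let $R$ be a $(k,D,q)$-region and $w>0$ a smooth non-random function on $R$. Let $(F,G)$ be a random pair of smooth functions, taking finitely many values, with $F\in\operatorname{span}(\psi_1,\ldots,\psi_r)$. Suppose that
\[
|F(x)-G(x)|\le w(x)\quad\text{and}\quad\bP\{|F(x)|\le3w(x)\}\le\eps\qquad\text{for all }x\in R.
\]
Then, for almost every $y\in(1,2)$, with probability at least $1-(2qrD)^{C(d,k)}\eps$,
\[
N(R;f,F)\le r\,\bigl[N(R;f,G-yw)+N(R;f,G+yw)\bigr].
\]
\end{lemma}

Throughout the paper,
\[
\theta=\theta(x)=x_1(1-x_1)\le\tfrac14 .
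\]
For the third lemma, fix $1\le p\le d$, a family $g_1,\ldots,g_p$, $f=(f_{p+1},\ldots,f_d)$ of type $(k,D)$, and a $(k,D,q)$-region $R$. For $i\le p$, fix a non-zero multiple $P_i$ of a monomial in $x_2,\ldots,x_d$, and a list $\cH_i$ of at most $q$ functions, each of type $(k,D)$. For $s\in\bZ^p$, put $T_i=P_ix_1^{s_i}$. Given $L$, we say that $e=(e_1,\ldots,e_p)$ is \emph{negligible at the point $x^0$} if each $e_i$ is identically a sum of at most $|I|$ products $c\,x^\gamma H(x)$ with
\[
|c|\le1,\qquad\gamma\in I,\qquad H\in\cH_i,\qquad|H(x^0)|\le\theta(x^0)^L\,|T_i(x^0)|.
\]

\begin{lemma}\label{lem:move}
Let $n\ge n_0(d,k)$, $D\le n^2$ and $L\ge\log^2n$. Let $s_1,\ldots,s_p$ be independent, each uniform on a set of at least $M$ consecutive integers in $[0,n]$. With probability at least $1-q(2D)^{C(d,k)}/M$, the following holds for every $e$. The system $(T+g+e,\,f)$ has at most $N(R;T+g,f)$ non-degenerate zeroes in $R$ at which $e$ is negligible.
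\end{lemma}

\section{Khovanskii's bounds and deduction of Theorem~\ref{thm:main} from Lemmas~\ref{lem:small}--\ref{lem:move}}

\begin{lemma}[Khovanskii's bounds]\label{lem:Kh}
\leavevmode
\begin{enumerate}
\item Let $X\subseteq\bR^a$ be given by at most $k$ equations and inequalities, strict or not. Suppose that they are polynomial, of degree at most $D$, in the coordinates and in $k$ exponentials of polynomials of degree at most two. Then $X$ has at most $(2D)^{C(a,k)}$ connected components.
\item If $f_1,\ldots,f_d$ is a family of type $(k,D)$, then $N((0,1)^d;f_1,\ldots,f_d)\le C(d,k)\,D^d$.
\end{enumerate}
\end{lemma}

The first part is the standard bound for Pfaffian sets; see~\cite{Kh} or~\cite[Section~3]{GV}. In the second part, it is essential that the power of $D$ does not depend on $k$. This also comes from Khovanskii's method, and we give the argument in Section~\ref{sec:Kh}.

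\subsection{Idea of the proof}
We take a parameter $L$, which may be as small as a power of $\log n$, and aim at a system of type $(C,L^{10})$. Shuffling boundedly many groups of $L$ coefficients, we can reach such a system by Lemmas~\ref{lem:small} and~\ref{lem:replace}. However, the gain in probability is only a power of $L$, and it has to beat the complexity of the curve cut out by the other equations. Initially this complexity is a power of $n$.

So we first lower the complexity to some large power of $L$. Where an equation has many terms of roughly maximal size, we shuffle about $\log n$ shorter groups, which does beat any power of $n$. Where it has few such terms, its largest term has a large and therefore well spread exponent, and Lemma~\ref{lem:move} applies.

\subsection{Preliminaries}
In this section and in Section~\ref{sec:claims}, the constants $C,c$ may depend on $d,\kappa,A$, and $n$ is large in terms of these parameters. We take $A$ to be a positive integer.

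\paragraph{General position.}
Non-degenerate zeroes survive small perturbations. We may therefore add a constant term to each non-random polynomial, and assume that its coefficients and the $v_{i,\al}$ are all algebraically independent over $\mathbb Q$. At a common zero $x$, one coefficient of each equation can be expressed through $x$ and the remaining ones. Doing this for the constant terms and counting transcendence degrees, we see that $x_1,\ldots,x_d$ are algebraically independent. In particular, $x_j\ne0,\pm1$, and any other coefficient can be eliminated instead. Hence $x_1,\ldots,x_d$ and any two coefficients of a random $F_i$ are algebraically independent. As a result, none of the comparisons made below ends in a tie at a common zero.

\paragraph{Reduction to one part of the cube.}
Permutations of the variables and the substitutions $x_j\mapsto1/x_j$, followed by clearing denominators, preserve our setting. Thus it is enough to fix $\sigma\in\{\pm1\}^d$, to write $F_i(x)$ for $F_i(\sigma_1x_1,\ldots,\sigma_dx_d)$, and to count zeroes in
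\[
\Omega=\{x\in(0,1)^d\colon\ \theta(x)>x_j(1-x_j)\text{ for }j>1\}.
\]
We will prove that, for integers $L$,
\begin{equation}\label{eq:goal}
\bP\bigl\{N(\Omega;F_1,\ldots,F_d)>CL^{37d}\bigr\}\le CL^{-A},\qquad(\log n)^{30d}\le L\le n^{1/4}.
\end{equation}
By Lemma~\ref{lem:Kh}, the total number of zeroes never exceeds $Cn^d$, which takes care of larger $L$ and of bounded $n$. Since $A$ is arbitrary, the choice $L=\lfloor t^{1/(40d)}\rfloor$ then gives~\eqref{eq:tail} with $b=1300$. The bound on the mean follows by integration.

\subsection{The terms of one polynomial}\label{sec:terms}
Let $F$ be one of the random polynomials. Choose a rational $\mu$ that exceeds exactly $\lfloor|I|/2\rfloor$ of the numbers $v_\al$, and put $\xi_\al=v_{\pi(\al)}-\mu$. The numbers $|\xi_\al|$ are distinct and non-zero, and
\[
F=\mu U+\sum_{\al\in I}T_\al,\qquad U=\sum_{\al\in I}\sigma^\al x^\al,\qquad T_\al=\xi_\al\sigma^\al x^\al.
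\]
Summing geometric progressions, we see that $U$ has type $(2^d,d)$. We call the elements of $I$ \emph{positions} and compare them coordinatewise. The \emph{content} of a set of positions is the unordered set of the $\xi_\al$ placed there.

\paragraph{Boxes, blocks and windows.}
Cut the range of $\al_1$ into $[0,2L)$, $[2L,4L)$, $[4L,8L),\ldots$, and the range of each other coordinate into $\{0\}$, $[1,2)$, $[2,4),\ldots$. An incomplete last interval is merged with the preceding one, so an interval starting at $a>0$ has length between $a$ and $3a$. Products of these intervals are \emph{boxes}. There are at most $L$ of them. The positions of the $L^4$ largest $|\xi_\al|$ in each box (all positions, if the box is smaller) are \emph{candidates}. There are at most $L^5$ candidates.

Cut the first side of each box, in a way that depends only on that side, into intervals of length between $2L$ and $4L$. Such an interval, with $\al_2,\ldots,\al_d$ fixed, is a \emph{block}. According to the parity of $\al_1$, a block splits into two \emph{windows}. Put $\ell=\lceil\log n\rceil^{25}$, and cut each window into \emph{short windows}, each made of between $\ell$ and $2\ell$ successive elements. A window or short window is \emph{balanced} if at least a quarter of its content is positive and at least a quarter is negative.

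The \emph{weight} of a block $W$ with first position $\gamma$ is
\[
\om_W(x)=x^\gamma\max_{\al\in W}|\xi_\al|.
\]
All terms in $W$ have size at most $\om_W$, and the one with the largest $|\xi_\al|$ has size at least $\theta^{4L}\om_W$. We write $\om_1(x)\ge\om_2(x)\ge\cdots$ for the weights in decreasing order.

\paragraph{Low and high positions.}
For $x\in\Omega$, let $m_j$ be the least power of two that is at least $\min\{n,(1-x_j)^{-1}\}$. The vector $m=(m_j)$ takes at most $L$ values. Let $\Omega_m$ be the interior of the set where it has a given value. A position $\al$ is \emph{$D$-low} if $\al_j\le Dm_j$ for all $j$, and \emph{$D$-high} otherwise. A block is $D$-low if all its positions are.

\paragraph{Rich and poor polynomials.}
We say that $F$ is \emph{$E$-rich at $x$} if at least $4L^2$ terms satisfy $|T_\al|>\theta^E\max_\beta|T_\beta|$, and \emph{$E$-poor} otherwise. We use the thresholds
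\[
E_0=L^{10},\qquad E_{j+1}=E_j^{C_1}\quad(0\le j\le d),
\]
where the large integer $C_1=C_1(d,\kappa,A)$ will be chosen in Section~\ref{sec:step2}. Put $k_0=d(A+6d+7)$. The next three claims are proved in Section~\ref{sec:claims}.

\begin{claim}\label{cl:typical}
With probability at least $1-CL^{-A}$, the polynomial $F$ is \emph{typical}, in the following sense.
\begin{itemize}
\item[\rm(a)] All short windows, and hence all windows, are balanced.
\item[\rm(b)] For each non-candidate $\al$, there are at least $4L^2$ candidates $\beta\le\al/2$ with $|\xi_\beta|>|\xi_\al|$.
\item[\rm(c)] For all $E\in\{L,16L,8E_0,\ldots,8E_d\}$, $x\in\Omega$ and $h>0$, at most $k_0$ candidates are $EL^7$-high and satisfy $\theta^Eh\le|T_\al|\le h$.
\item[\rm(d)] If $E\in\{E_1,\ldots,E_{d+1}\}$, $E\le n$, and $F$ is $E$-poor at $x\in\Omega$, then the position of the largest term at $x$ has $\al_1>EL^{-A-4}$.
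\end{itemize}
\end{claim}

A block containing a candidate will be called a \emph{candidate block}.

\begin{claim}\label{cl:blocks}
Let $F$ be typical and $x\in\Omega$. The $L$ heaviest blocks are candidate blocks. Furthermore, let $E\in\{8L,4E_0,\ldots,4E_d\}$ and $h\ge\om_L$. Then at most $k_0$ blocks that are not $EL^8$-low satisfy $\theta^Eh\le\om_W\le h$, and all of them are candidate blocks.
\end{claim}

Let $\cT_D$ be the linear operator that replaces each factor $x_j^{\al_j}$ of a monomial by its Taylor polynomial at $x_j=1$ of order $24D-1$.

\begin{claim}\label{cl:taylor}
If $x\in\Omega$, $D\ge L$ and $\al$ is $D$-low, then $|\cT_Dx^\al-x^\al|\le\theta^{D/L}x^\al$.
\end{claim}

\subsection{Patterns and approximants}\label{sec:patterns}
Until Section~\ref{sec:end}, assume that $E_{d+1}\le n$. There are $d+1$ pairs $(E,E')=(E_j,E_{j+1})$ and at most $d$ random polynomials. Hence, at each $x\in\Omega$, there is a pair for which every random $F_i$ is either $E$-rich or $E'$-poor.

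A \emph{pattern} consists of a pair $(E,E')$, a vector $m$, a labelling of the random polynomials as rich or poor, and an outcome of the following comparisons:
\begin{itemize}
\item for a rich polynomial, of $\theta^a\om_W$ with $\om_{W'}$, for all candidate blocks $W\ne W'$ and all $a\in\{0,8L,2E,4E\}$;
\item for a poor polynomial, of $\theta^a|T_\al|$ with $|T_\beta|$, for all candidates $\al\ne\beta$ and $a\in\{0,E'\}$.
\end{itemize}
Let $R\subseteq\Omega_m$ be the set where all these strict inequalities hold. Let $R^+\supseteq R$ be the subset of $\Omega_m$ where those for the rich polynomials hold. Then $R^+$ is a $(2,E^2,CL^{10})$-region and $R$ is a $(2,n^2,CL^{10})$-region.

The comparisons are linear in $(\log x_1,\ldots,\log x_d,\log\theta)$, and $q$ hyperplanes cut $\bR^{d+1}$ into at most $(q+1)^{d+1}$ cells. Therefore,
\begin{equation}\label{eq:patterns}
\text{at most }L^{11d+13}\text{ patterns have }R\ne\varnothing.
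\end{equation}
The same bound holds for the number of outcomes that occur for a single polynomial.

Suppose that all random polynomials are typical, and consider the pattern of a common zero, with labels that are correct at that zero. We now list its properties and define the approximants.

\paragraph{A rich polynomial.}
Let $k=k_i$ be a constant attached to the polynomial $F=F_i$, to be chosen in Section~\ref{sec:step3}. By Claim~\ref{cl:blocks}, the $L$ heaviest blocks and their order are constant on $R^+$. Since $4L^2$ positions occupy at least $L$ blocks,
\begin{equation}\label{eq:rich}
\om_L>\theta^{2E}\om_1
\end{equation}
holds at the zero, and hence on $R^+$. By the same claim, the sets
\[
\cB=\{W\text{ not }4EL^8\text{-low}\colon\om_W>\theta^{4E}\om_1\},\quad
\cB'=\{W\text{ not }8L^9\text{-low}\colon\theta^{8L}\om_{2k}<\om_W<\om_{2k}\}
\]
are constant on $R^+$ and have at most $k_0$ elements each.

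To get $G$ from $F$, keep $\mu U$ and the blocks of $\cB$, apply $\cT_{4EL^8}$ to the $4EL^8$-low blocks, and discard the rest. To get $G'$ from $F$, keep $\mu U$, the $2k$ heaviest blocks and the blocks of $\cB'$, apply $\cT_{8L^9}$ to the other $8L^9$-low blocks, and discard the rest. Put
\[
w=\theta^{3E}\om_1,\qquad w'=\theta^{7L}\om_{2k}.
\]
We have $|I|\,\theta^L\le\frac12$. So Claim~\ref{cl:taylor} and~\eqref{eq:rich} give
\begin{equation}\label{eq:errors}
|F-G|\le w,\qquad|F-G'|\le\tfrac12w',\qquad3w\le\tfrac12w'\qquad\text{on }R^+,
\end{equation}
however the contents of the blocks are arranged inside them. For real $y$, the function $G+yw$ has type $(k_*,E^2)$ and $G'+yw'$ has type $(2k+k_*,L^{10})$, where $k_*=k_0+2^d+2$.

\paragraph{A poor polynomial.}
By~(b), every non-candidate term is smaller than $4L^2$ candidate terms. Hence $F$ is $E'$-poor throughout $R$, and its largest term $T$ is the same candidate term throughout $R$. By~(d), the first side of its box has length at least
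\[
M=\tfrac12E'L^{-A-4}.
\]
Among the other candidates, let $\cC$ consist of the $k_0$ largest on $R$ that are $L^8$-high (all of them, if there are fewer). Write $F=T+g+e$, where
\[
g=\mu U+\sum_{\beta\in\cC}T_\beta+\sum\nolimits'\cT_{L^8}T_\beta
\]
and $\sum'$ runs over the $L^8$-low candidates other than that of $T$. Then $T+g$ has type $(k_*,L^{10})$. Let the list $\cH$ consist of all candidate terms $T_\beta\ne T$, and of the remainders $T_\beta-\cT_{L^8}T_\beta$ of the terms in $\sum'$.

With this list, $e$ is negligible at every point of $R$. Indeed, the remainders have size at most $\theta^L|T|$ by Claim~\ref{cl:taylor}. The same holds for the discarded high candidates, by~(c). Finally, let $\al$ be a non-candidate. Since $F$ is poor, one of the $4L^2$ candidates $\beta$ provided by~(b) has $|T_\beta|\le\theta^{E'}|T|$. Then $T_\al=c\,x^{\al-\beta}T_\beta$ with $|c|<1$.

\medskip
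Without assuming typicality, call a pattern \emph{admissible} if $R\ne\varnothing$ and the properties just listed hold. We have shown that, when all polynomials are typical, the sets $R$ of the admissible patterns cover the common zeroes in $\Omega$. Note that the admissible patterns, and their $R,R^+,\cB,\cB',w,w'$, depend on a polynomial labelled rich \emph{only through the contents of its blocks}. The arrangement inside the blocks is still at our disposal.

\subsection{The three replacements}
Our probability space is finite. Hence, whenever we use Lemma~\ref{lem:replace}, we can choose one non-random $y$ that suits all outcomes and patterns.

\subsubsection{Shuffling short windows}\label{sec:step1}
We replace the rich polynomials $F$ by $G\pm yw$ on $R$, one after another. Each replacement doubles the number of systems under consideration.

Condition on the other polynomials and on the contents of the short windows of $F$, and suppose that the latter are balanced. Fix an admissible pattern. Put $K=\lceil\log n\rceil$. In each of the $2K$ heaviest blocks, select the short window containing the largest $|\xi_\al|$. Condition also on the arrangement outside the selected windows. Now $F$ lies in the span of at most $4K\ell+1\le L$ non-random polynomials.

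At $x\in R$, each selected window contributes $Y(x_1^2)$ to $F$, where $Y$ is as in Lemma~\ref{lem:small} with $\tau=\theta^{4L}\om_L$. Since $x_1^2(1-x_1^2)\ge\theta^2$, and $\tau\theta^{6\ell}\ge3w$ by~\eqref{eq:rich}, we get
\[
\bP\{|F(x)|\le3w(x)\}\le\ell^{-K/50}=K^{-K/2}.
\]
All the equations have type $(C,n^2)$. By Lemma~\ref{lem:replace} and~\eqref{eq:errors}, the replacement costs a factor at most $L$, except with probability $n^CK^{-K/2}$. The sum of these probabilities over all patterns, systems and rich polynomials is less than $L^{-A}$.

\subsubsection{Moving the largest terms}\label{sec:step2}
Next, we replace all the poor polynomials simultaneously by $T+g$, and enlarge $R$ to $R^+$.

Fix $(E,E')$, $m$ and the labelling. Condition on the rich polynomials and on the contents of the boxes of the poor ones. We can then identify a candidate by its value $\xi$. Fix the following data: the outcomes and the signs $\pm$ for the rich polynomials, and, for each poor one, the candidate that is to serve as $T$, the sign of $T$, and the set $\cC$. There are at most $L^C$ choices. We consider only those in which the box of each $T$ has first side of length at least $M$.

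Now condition on the positions of the other candidates, and on the last $d-1$ coordinates of the position of each $T$. This determines $g$ and $\cH$. The first coordinate $s$ of that position is uniform on the side of its box, with at most $L^5\le M/2$ points removed. So its law is at most twice the uniform one. These coordinates are independent for different polynomials.

We apply Lemma~\ref{lem:move} to the region $R^+$, with $D=E^2$ and $q=CL^{10}$. The functions $f$ are the replaced rich polynomials and the non-random ones. Summed over all the data, the probability of failure is at most $E^C/E'$, where $C$ does not depend on $C_1$. We choose $C_1$ so large that this is at most $L^{-A}$. For an admissible pattern, $e$ is negligible throughout $R$. Thus the number of non-degenerate zeroes in $R$ before this replacement is at most their number in $R^+$ after it.

\subsubsection{Shuffling long windows}\label{sec:step3}
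The equations and the region now have degree parameter at most $E_{d+1}^2=L^C$. We replace the functions $G\pm yw$ by $G'\pm y'w'$ on $R^+$, in increasing order of the index $i$.

Condition on the other polynomials and on the contents of the windows of $F=F_i$, and suppose that these windows are balanced. Fix an admissible pattern. In each of the $2k_i$ heaviest blocks, select the window containing the largest $|\xi_\al|$, and condition on the arrangement outside these windows. Then $G\pm yw$ lies in the span of a non-random family of type $(k_*,E^2)$ with at most $4k_iL+1\le L^2$ members. By~\eqref{eq:errors}, it differs from $G'$ by at most $w'$ on $R^+$.

Apply Lemma~\ref{lem:small} with $L$ in place of $\ell$ and $\tau=\theta\om_{2k_i}$. Since $\tau\theta^{6L}\ge4w'$, at each point of $R^+$ we have
\[
\bP\{|G\pm yw|\le3w'\}\le\bP\{|F|\le4w'\}\le L^{-k_i/50}.
\]
By Lemma~\ref{lem:replace}, the replacement costs a factor at most $L^2$ for all patterns and systems, except with probability $L^{B_i-k_i/50}$. The constant $B_i$ depends on the numbers $k_j$ with $j<i$, through the equations already replaced. It does not depend on $k_i$, because Lemma~\ref{lem:replace} puts no restriction on the type of the approximant. We can therefore choose the constants $k_i\ge50(B_i+A)$ successively.

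\subsection{End of the proof of Theorem~\ref{thm:main}}\label{sec:end}
Outside an event of probability $CL^{-A}$, all polynomials are typical and all replacements succeed. Each final system has type $(C,L^{10})$, so it has at most $CL^{10d}$ non-degenerate zeroes by the second part of Lemma~\ref{lem:Kh}. Together with~\eqref{eq:patterns}, this gives
\[
N(\Omega;F_1,\ldots,F_d)\le L^{11d+13}\,(2L)^d\,(2L^2)^d\cdot CL^{10d}\le CL^{37d}.
\]

It remains to consider the case $E_{d+1}>n$. Here the original polynomials already have type $(C,E_{d+1}^2)$. Label all random polynomials as rich, and drop~\eqref{eq:rich} and everything concerning $\cB$, $G$ and $w$ from the definition of admissibility. The estimate $|F-G'|\le\frac12w'$ does not use them. Now perform only the third replacement, with $F$ in place of $G\pm yw$. This proves~\eqref{eq:goal} in all cases. \hfill$\Box$

\section{Wronskians along a curve. Proof of Lemma~\ref{lem:replace}}

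Here $C=C(d,k)$. Let $\Gamma$ be the set of $x\in(0,1)^d$ where $f_1,\ldots,f_{d-1}$ vanish and have independent gradients. It is an analytic curve, and
\[
\partial\psi=\det(\nabla f_1,\ldots,\nabla f_{d-1},\nabla\psi)
\]
is differentiation along a nowhere vanishing tangent field. By Lemma~\ref{lem:Kh}, $\Gamma$ has at most $(2D)^C$ components. On each of them, an analytic function either vanishes identically or has isolated zeroes. Isolated zeroes are components of the zero set, so Lemma~\ref{lem:Kh} counts them too. In particular, $\Gamma\cap R$ has at most $q(2D)^C$ components.

\paragraph{Test points.}
The non-degenerate zeroes of $(f,F)$ in $R$, for all values of $F$ together, form a finite set. In each component of $\Gamma\cap R$, choose a compact arc whose interior contains all points of this set lying on that component.

For each arc, choose a subfamily $\psi_{j_1},\ldots,\psi_{j_a}$ that is a basis for the span of the restrictions of $\psi_1,\ldots,\psi_r$. By analyticity, none of the Wronskians
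\[
W(\psi_{j_1}),\quad W(\psi_{j_1},\psi_{j_2}),\quad\ldots,\quad W(\psi_{j_1},\ldots,\psi_{j_a}),
\]
taken with respect to $\partial$, vanishes identically on the arc. After clearing positive denominators, each is a polynomial of degree at most $Cr^2D$ in $x$ and the $k$ monomials. Hence each has at most $(2rD)^C$ zeroes on the arc.

Cut the arcs at these zeroes, and call the end-points of the pieces \emph{test points}. They are non-random, they lie in $R$, and there are at most $(2qrD)^C$ of them. In the interior of a piece, the Wronskians do not vanish. By P\'olya's form of Rolle's theorem~\cite{Polya}, a non-trivial combination of $\psi_{j_1},\ldots,\psi_{j_a}$ then has fewer than $a\le r$ zeroes there.

\paragraph{Counting the pieces that contain a zero.}
With probability at least $1-(2qrD)^C\eps$, we have $|F|>3w$ at all test points. Suppose that this happens, and take a piece containing a non-degenerate zero of $(f,F)$. At that zero $|G|\le w$, while at the ends of the piece $|G|>2w$. So $G/w$ takes one of the values $\pm y$ in the interior of the piece. For almost every $y$, both are regular values of $G/w$ on $\Gamma\cap R$, for every value of $G$. We thus get a non-degenerate zero of $(f,G-yw)$ or of $(f,G+yw)$ inside the piece. Since the piece contains fewer than $r$ zeroes of $F$, the lemma follows. \hfill$\Box$

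\medskip\noindent{\bf Remark.}
Wronskians were used by Koiran, Portier and Tavenas~\cite{KPT} to count the zeroes of a sparse polynomial on a curve of low degree. In Lemma~\ref{lem:replace}, the number of their zeroes affects only the exceptional probability and does not enter the count.

\section{Moving one exponent. Proof of Lemma~\ref{lem:move}}

Again $C=C(d,k)$. Put $\delta=2^{-L}$, so that $\delta$ is smaller than any fixed negative power of $n$.

\subsection{The exponents as coordinates}
Let $Z$ be the $p$-dimensional manifold of points of $(0,1)^d$ where $f=0$, the gradients of $f$ are independent, and $g_iP_i<0$ for all $i$. Define $\phi\colon Z\to\bR^p$ by
\begin{equation}\label{eq:phi}
g_i+P_i\,x_1^{\phi_i}=0 .
\end{equation}
The non-degenerate zeroes of $(T+g,f)$ are the regular points of $\phi$ with $\phi=s$. Near a regular point, we use $\phi$ as a coordinate system.

Consider the functions $\rho$ defining $R$, together with $x_j$, $1-x_j$, $-g_iP_i$, and the sum of the squared maximal minors of the Jacobian matrix of $f$ (equal to $1$ if $p=d$). Let $Z_\eta$ be the part of $Z$ where all of them are at least $\eta$. These sets are compact and exhaust $Z\cap R$ as $\eta\downarrow0$.

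There are finitely many $s$, and a failure of the conclusion is witnessed by finitely many zeroes. We will check below that these zeroes lie in $Z$. Hence it suffices to count zeroes in $Z_\eta$, for a small enough $\eta$. We choose $\eta$ so that each of the functions above equals $\eta$ only on a null subset of $Z$.

\subsection{The exceptional exponents}
The functions $H/(\theta^2g_i)$ with $H\in\cH_i$, and the functions $\delta x_j$, will be called \emph{witnesses}. Consider the following subsets $Y$ of $Z$, at most $Cq$ in number:
\begin{itemize}
\item the $\eta$-level sets just mentioned, and the critical set of $\phi$;
\item for each witness $h$ and each $i\le p$, the set of regular points at which
\[
|h|\le2\delta\quad\text{and}\quad|\partial h/\partial\phi_i|\ge\delta^{1/2}.
\]
\end{itemize}
Call $s$ \emph{exceptional} if it is within sup-distance $1$ of one of the sets $\phi(Y)$.

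In the variables $u_j=-\log x_j$ and $\phi_i$, equation~\eqref{eq:phi} involves the exponential of a quadratic polynomial. The derivatives of $\phi$ are rational in these variables and in the exponentials already present, and $\partial h/\partial\phi_i$ is a ratio of two Jacobians. Thus the graph of $\phi$ over each $Y$ is covered by the first part of Lemma~\ref{lem:Kh}. Projections do not increase the number of components. So, with $V=(2D)^C$, the sum of $\phi(Y)$ and any coordinate box meets every line parallel to an axis in at most $V$ intervals.

For $Y$ of the first kind, $\phi(Y)$ is a null set, by the choice of $\eta$ and Sard's theorem. For $Y$ of the second kind, replace the component $\phi_i$ of $\phi$ by $h$. The new map has at most $V$ regular preimages of any point, by Lemma~\ref{lem:Kh}. On $Y$, its Jacobian is at least $\delta^{1/2}$ times that of $\phi$ in absolute value. The area formula gives
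\[
\operatorname{vol}\bigl(\phi(Y)\cap[-1,n+1]^p\bigr)\le\delta^{-1/2}\cdot V\cdot4\delta\,(n+2)^{p-1}\le1 .
\]

Let $\Pi$ be the box formed by the unit cubes centered at the possible values of $s$. Thicken $\phi(Y)$ by $[-2,2]$ in each coordinate direction in turn. Each step adds length at most $4V$ on every line in that direction, and so adds at most a fraction $4V/M$ of $\Pi$. The resulting set contains the unit cube around every $s$ within distance $1$ of $\phi(Y)$. Summing over $Y$, we obtain
\[
\bP\{s\text{ is exceptional}\}\le CqV/M .
\]

\subsection{At most one zero on each sheet}
Let $s$ be non-exceptional, and let $Q$ be the open cube with center $s$ and half-side $\delta^{2/3}$. The map $\phi\colon Z_\eta\cap\phi^{-1}(Q)\to Q$ is a proper local diffeomorphism. Its domain is therefore a finite union of sheets, each mapped diffeomorphically onto $Q$. Each sheet contains a non-degenerate zero of $(T+g,f)$ lying in $R$.

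Let $x^0\in R$ be a non-degenerate zero of $(T+g+e,f)$ at which $e$ is negligible. At this point $|e_i|\le\frac12|T_i|$, whence $g_iP_i<0$ and $|g_i|\ge\frac12|T_i|$. So $x^0\in Z$, as promised, and we may assume that $x^0\in Z_\eta$. The witnesses $h=H/(\theta^2g_i)$ that occur in the representation of $e$ satisfy $|h(x^0)|\le2\theta^{L-2}\le\delta$. Wherever these witnesses are at most $2\delta$ in absolute value, the equations $T_i+g_i+e_i=0$ on $Z$ take the form
\begin{equation}\label{eq:fixed}
\phi_i+\Psi_i=s_i,\qquad\Psi_i=\frac{\log\bigl(1+\theta^2\sum c\,x^\gamma h\bigr)}{\log x_1}.
\end{equation}
View $\Psi_i$ as a function of $x$ and of the values of the witnesses. Since $|\log x_1|\ge\theta$ and $x_1\log^2x_1\ge\theta^2$, we have
\[
|\Psi_i|+|\nabla_x\Psi_i|\le Cn^{d+1}\delta,\qquad\sum_h|\partial\Psi_i/\partial h|\le Cn^d .
\]
In particular, $\phi(x^0)\in Q$, so $x^0$ lies on a sheet.

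On that sheet, every witness satisfies $|\partial h/\partial\phi_j|<\delta^{1/2}$ as long as $|h|\le2\delta$. Along a segment in $Q$ starting from $\phi(x^0)$, a witness occurring in~\eqref{eq:fixed} can then change by at most $2p\,\delta^{7/6}<\delta$. Hence it stays below $2\delta$ in absolute value on the whole sheet. The witnesses $\delta x_l$ give $|\partial x_l/\partial\phi_j|<\delta^{-1/2}$. By the chain rule, $\Psi$ has Lipschitz constant at most $Cn^{d+1}\delta^{1/2}<1$ as a function of $\phi\in Q$. Thus $x^0$ is the only solution of~\eqref{eq:fixed} on its sheet, which proves the lemma. \hfill$\Box$

\medskip\noindent{\bf Remark.}
The volume estimate is in the spirit of the quantitative Sard theorem (see~\cite{YC}). The passage from volume to lattice points goes back to Davenport~\cite{Dav}.

\section{Anti-concentration for permuted polynomials. Proof of Lemma~\ref{lem:small}}

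In this section, the constants are numerical.

\subsection{A Diophantine alternative}
The use of height bounds to pass to a power of the variable is an idea of Konyagin~\cite{Kon}. The passage from a real parameter to a nearby algebraic one is familiar from work on Bernoulli convolutions, such as~\cite{BV}. We write $\|P\|_1$ for the sum of the absolute values of the coefficients of $P$. It bounds the Mahler measure $\mathsf M(P)$.

\begin{claim}\label{cl:dioph}
Let $H$ be a sufficiently large integer and $z\in(0,1)$. There is $p\in\{1,H^4\}$ such that
\[
|P(z^p)|\ge\bigl(z(1-z)\bigr)^{H^{12}}
\]
for all non-zero $P\in\bZ[X]$ with $\deg P<H$ and $\|P\|_1\le H$.
\end{claim}

\begin{proof}
Suppose that $P_1$ violates the bound for $p=1$, and $P_2$ violates it for $p=H^4$. Put $\widetilde P_2(X)=P_2(X^{H^4})$.

First, $P_1$ and $\widetilde P_2$ have no common real root $\gamma\notin\{0,\pm1\}$. By the theorem of Blanksby and Montgomery~\cite{BM}, a non-zero algebraic integer of degree $\nu$ that is not a root of unity has Mahler measure at least $1+(52\nu\log6\nu)^{-1}$. An algebraic number that is not an algebraic integer has Mahler measure at least $2$. So the logarithmic Weil height of $\gamma$ would be at least $cH^{-3}$, and that of $\gamma^{H^4}$ at least $cH$. But the roots of $P_2$ have height at most $\log H$.

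Next, let $Q=(X^3-X)P_1\widetilde P_2$. By Mahler's bound~\cite{Mahler}, the roots of a square-free integer polynomial of degree $\nu$ and measure $\mathsf M$ are at least $\nu^{-(\nu+2)/2}\mathsf M^{1-\nu}$ apart. Since $\deg Q\le2H^5$ and $\mathsf M(Q)\le H^2$, distinct roots of $Q$ are at least $\eta=e^{-H^6}$ apart.

Let $\gamma$ be a root of $Q$ nearest to $z$. All other roots are at distance at least $\eta/2$ from $z$. If $\gamma$ is not real, then so is $\gamma$ itself, because $\bar\gamma$ is equally near. If $\gamma\in\{0,\pm1\}$, then $|z-\gamma|\ge z(1-z)$. In the remaining case, $\gamma$ is not a root of both $P_1$ and $\widetilde P_2$. Hence one of these two polynomials has all its roots at distance at least $\frac12\eta z(1-z)$ from $z$. Its absolute value at $z$ is at least
\[
\bigl(\tfrac12\eta z(1-z)\bigr)^{H^5}\ge\bigl(z(1-z)\bigr)^{H^{12}},
\]
a contradiction.
\end{proof}

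\subsection{The characteristic function of one polynomial}

\begin{claim}\label{cl:char}
Let $(X_0,\ldots,X_{\nu-1})$ be a uniform permutation of $\{0,\ldots,\nu-1\}$, $\nu\ge3$, and let $Y=\sum_jv_jz^{X_j}$. Let $J\subseteq\{1,\ldots,\nu-1\}$ with $|J|\ge\nu/4$. Then, for real $\zeta$,
\[
\bigl|\bE e^{{\rm i}\zeta Y}\bigr|\le\frac1{|J|}\sum_{j\in J}\Bigl|\frac1\nu\sum_{s=0}^{\nu-1}e^{{\rm i}\zeta(v_0-v_j)z^s}\Bigr|+\frac4{\sqrt\nu}.
\]
\end{claim}

\begin{proof}
Put $\Phi=e^{{\rm i}\zeta Y}$, and
\[
h(s)=\bE[\Phi\mid X_0=s],\quad h_j(s,t)=\bE[\Phi\mid X_0=s,X_j=t],\quad\eps_j=\|h_j(X_0,X_j)-h(X_0)\|_2 .
\]
Given $X_0=s$, the functions $a_j=h_j(s,\cdot)-h(s)$ have mean zero on the remaining $\nu-1$ places. Hence, conditionally,
\[
\bE\Bigl|\sum_ja_j(X_j)\Bigr|^2=\frac{\nu-1}{\nu-2}\sum_j\|a_j\|_2^2-\frac1{\nu-2}\Bigl\|\sum_ja_j\Bigr\|_2^2\le2\sum_j\|a_j\|_2^2 .
\]
The inner product of $\sum_ja_j(X_j)$ with $\Phi$ equals $\sum_j\|a_j\|_2^2$. By the Cauchy--Schwarz inequality, this sum is at most $2$. Averaging over $s$, we get $\sum_j\eps_j^2\le2$.

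Let $\chi_j(s)=e^{{\rm i}\zeta(v_0-v_j)z^s}$. Exchanging the places of $v_0$ and $v_j$ shows that
\[
h_j(s,t)\overline{\chi_j(s)}=h_j(t,s)\overline{\chi_j(t)}.
\]
So $b_j=h\overline{\chi_j}$ satisfies $\|b_j(X_0)-b_j(X_j)\|_2\le2\eps_j$. The square of the left-hand side is at least $2\operatorname{Var}[b_j(X_0)]$. Since $|b_j|\le1$, it follows that
\[
|\bE\Phi|=|\bE[b_j(X_0)\chi_j(X_0)]|\le|\bE\chi_j(X_0)|+\sqrt2\,\eps_j .
\]
It remains to average over $j\in J$.
\end{proof}

\subsection{End of the proof of Lemma~\ref{lem:small}}
Let $H=\lfloor\ell^{1/12}\rfloor$, so that $k\le\sqrt H$. Take $p$ from Claim~\ref{cl:dioph}, and put
\[
\delta=\tau\bigl(z(1-z)\bigr)^{3\ell},\qquad S(\zeta)=\frac1H\sum_{r=0}^{H-1}e^{{\rm i}\zeta z^{pr}} .
\]
Let $\|\cdot\|$ denote the $L^{2k}$ norm for the uniform probability measure on $[-1/\delta,1/\delta]$. On this interval, the Fej\'er density with Fourier transform $(1-|t|/\delta)_+$ is at least $c\delta$. Therefore,
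\[
\|S(a\,\cdot)\|^{2k}\le C\,\bP\Bigl\{\Bigl|a\sum_{j=1}^k\bigl(z^{pr_j}-z^{pr_j'}\bigr)\Bigr|<\delta\Bigr\},
\]
where $r_j,r_j'$ are independent and uniform on $\{0,\ldots,H-1\}$. Suppose that $|a|\ge\tau z^{2\ell}$. By Claim~\ref{cl:dioph}, the event on the right then forces the polynomial $\sum_j(X^{r_j}-X^{r_j'})$ to be zero. This has probability at most $k!/H^k$, so $\|S(a\,\cdot)\|\le CH^{-1/4}$.

Apply Claim~\ref{cl:char} to one of the polynomials $Y$, choosing $v_0$ and $J$ so that $|v_0-v_j|\ge\tau$ for $j\in J$. Apart from fewer than $H^5$ points, the range of $s$ is a disjoint union of translates of $\{0,p,\ldots,(H-1)p\}$. Thus $|\bE e^{{\rm i}\zeta Y(z)}|$ is at most $C/H$ plus an average of functions $|S(a\zeta)|$ with $|a|\ge\tau z^{2\ell}$. Its norm is at most $CH^{-1/4}$.

By Esseen's inequality~\cite{Esseen} and H\"older's inequality, the probability in the lemma is at most
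\[
C\delta\int_{-1/\delta}^{1/\delta}\prod_{j=1}^{2k}\bigl|\bE e^{{\rm i}\zeta Y_j(z)}\bigr|\,{\rm d}\zeta\le C\bigl(CH^{-1/2}\bigr)^k\le\ell^{-k/50}.
\]
This completes the proof. \hfill$\Box$

\section{Proof of Claims~\ref{cl:typical}--\ref{cl:taylor}}\label{sec:claims}

We return to the notation of Section~\ref{sec:terms} and write $u_j=-\log x_j$. Suppose that $x\in\Omega$ and $\al_j>Dm_j$, with $D\ge1$. Then $m_j<n$, so $m_ju_j\ge m_j(1-x_j)\ge1$. Consequently,
\begin{equation}\label{eq:high}
\log(1/\theta)\le u_j+\log n\le Lm_ju_j,\qquad x^\al\le\theta^{D/L}.
\end{equation}

\subsection{Proof of Claim~\ref{cl:typical}}
We use Chernoff's bounds for sampling without replacement~\cite{Hoe}.

\paragraph{Property (a).}
It fails with probability at most $2|I|e^{-c\ell}\le L^{-A}$.

\paragraph{Property (b).}
Let $B$ be a box with $|B|>L^4$ and lowest corner $a$. The set $B^-=\{\beta\le a/2\}$ has at least $c|B|/L$ elements. Mark the $\lfloor L^4|I|/(2|B|)\rfloor$ values $\xi$ of largest modulus. On average, $B$ receives at most $L^4/2$ of them and $B^-$ at least $cL^3$. So, except with probability $2e^{-cL^3}$, $B$ receives at most $L^4$ and $B^-$ at least $4L^2$. In that case, the non-candidates of $B$ are unmarked.

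Write $\beta\prec\al$ if $\beta\le\al/2$ and $|\xi_\beta|>|\xi_\al|$. This is a strict partial order. After a union bound over boxes, each non-candidate has at least $4L^2$ predecessors. Given a non-candidate $\al$, choose a minimal non-candidate $\al'\preceq\al$. All predecessors of $\al'$ are candidates, and they precede $\al$.

\paragraph{Property (c).}
Condition on the contents of the boxes. Let $k=A+6d+7$. Fix $E$, an index $j$, a value of $m_j$, and $k$ candidate values whose boxes have $j$th side longer than $\frac12EL^7m_j$. This length condition is necessary for $\al_j>EL^7m_j$. Condition on all coordinates of the $k$ positions except the $j$th.

Suppose that, for some $h$ and some $x\in\Omega$ with this $m_j$, all $k$ positions satisfy $\al_j>EL^7m_j$ and $\theta^Eh\le|T_\al|\le h$. Taking logarithms and using~\eqref{eq:high}, we get
\[
\Bigl|\al_j-\frac1{u_j}\Bigl(\log|\xi_\al|-\log h-\sum_{l\ne j}\al_lu_l\Bigr)\Bigr|\le ELm_j
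\]
for each of them. So the vector of $j$th coordinates is within sup-distance $ELm_j$ of a subspace of $\bR^k$ of dimension at most $d+1$, which does not depend on $x$ or $h$. Choose a minor of largest modulus in a basis of this subspace. It selects at most $d+1$ coordinates, of which the others are, on the subspace, linear combinations with coefficients in $[-1,1]$.

Given the selected coordinates of our vector, each other one is thus confined to an interval of length $CELm_j$. The law of the vector is at most a constant times the product of the uniform laws on the sides. Hence our event has probability at most $CL^{-6(k-d-1)}$. We made at most $CL^{5k+1}$ choices, so the total is at most $CL^{-A}$. Outside this event, fewer than $k$ of the candidates in~(c) are high in any one direction $j$.

\paragraph{Property (d).}
Let $B$ be a box whose lowest corner $a$ has $a_1\le EL^{-A-4}$. The set
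\[
B^+=\{\beta\colon\beta_1\le E,\ \beta_j\le a_j\text{ for }j>1\}
\]
has at least $cL^{A+4}|B|$ elements. Mark the $\lceil L^3|I|/|B^+|\rceil$ values of largest modulus. Except with probability $CL^{-A-1}$, $B$ receives none of them and $B^+$ receives at least $4L^2$. Each marked $\beta\in B^+$ then satisfies $|T_\beta|>x_1^E|T_\al|\ge\theta^E|T_\al|$ for all $\al\in B$. So the largest term cannot lie in $B$ at a point where $F$ is $E$-poor. A union bound over boxes completes the proof. \hfill$\Box$

\subsection{Proof of Claim~\ref{cl:blocks}}
Let $\al$ be the position of the largest $|\xi_\al|$ in a block $W$. If $\al$ is not a candidate, the $4L^2$ positions given by~(b) occupy at least $L$ blocks. Each of these is heavier than $W$, which proves the first assertion. Each also has weight at least $x^{-\al/2}|T_\al|$, so
\begin{equation}\label{eq:noncand}
|T_\al|\le x^{\al/2}\om_L .
\end{equation}

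Now suppose that $W$ is not $EL^8$-low and $\theta^Eh\le\om_W\le h$. Then $\al$ is $2EL^7$-high, and $\theta^{2E}h\le|T_\al|\le h$. If $\al$ were not a candidate, \eqref{eq:high} and~\eqref{eq:noncand} would give $|T_\al|\le\theta^{EL^6}h$, a contradiction. Property~(c), with $2E$ in place of $E$, bounds the number of such blocks by $k_0$. \hfill$\Box$

\subsection{Proof of Claim~\ref{cl:taylor}}
If $x_j\le\frac12$, then $m_j=2$ and $\al_j\le2D$, so the factor $x_j^{\al_j}$ is unchanged. Otherwise, $\al_j(1-x_j)\le\min\{2D,2n\theta\}$, and $x_j^{\al_j}\ge e^{-4D}$. By Lagrange's formula, the relative error in this factor is at most
\[
e^{4D}\binom{\al_j}{24D}(1-x_j)^{24D}\le e^{4D}\min\{\tfrac14,n\theta\}^{24D}\le\min\{\tfrac14,n\theta\}^{20D}.
\]
Considering the cases $\theta\le n^{-2}$ and $\theta>n^{-2}$, we see that $\min\{\frac14,n\theta\}\le\theta^{1/(2\log n)}$. So the relative error in the product is at most $2d\,\theta^{10D/\log n}\le\theta^{D/L}$. \hfill$\Box$

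\section{Proof of the second part of Lemma~\ref{lem:Kh}}\label{sec:Kh}

We run Khovanskii's induction while keeping track of two degrees. For $0\le r\le k$, let
\[
\mathcal M_r=\{(x,y)\in(0,\infty)^{d+k}\colon y_l=x^{\al_l}\text{ for }l\le r\}.
\]
Consider systems of $d+k-r$ polynomials of degree at most $D$ in $x$ and at most $D'$ in $y$. Let $N_r(D,D')$ be the supremum of the number of their non-degenerate zeroes on $\mathcal M_r$. We need to bound $N_k(D,1)$. The bihomogeneous B\'ezout theorem gives $N_0(D,D')\le\binom{d+k}dD^d(D')^k$. So it is enough to show that
\[
N_r(D,D')\le2N_{r-1}(CD,CD'),\qquad C=C(d,k).
\]

Take finitely many non-degenerate zeroes on $\mathcal M_r$, and perturb the constant terms generically. The polynomials now define a smooth curve, closed as a subset of $\mathcal M_{r-1}$. Our zeroes persist as zeroes of $\psi=\log y_r-\log x^{\al_r}$ on this curve, and all zeroes of $\psi$ on it are simple. In logarithmic coordinates, $\mathcal M_{r-1}$ is a linear space and $\psi$ is linear. Hence the derivative of $\psi$ along the tangent field given by the Jacobian determinant is a polynomial of degrees at most $CD$ and $CD'$.

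Between consecutive zeroes of $\psi$, this derivative changes sign, so it takes a small generic value transversally. This accounts for all our zeroes except at most one on each non-compact component. Each of the finitely many non-compact components involved meets the hypersurface
\[
\sum_j(x_j+x_j^{-1})+\sum_l(y_l+y_l^{-1})=t
\]
transversally, for large generic $t$. After clearing denominators, this equation has bounded degree. Both contributions are therefore at most $N_{r-1}(CD,CD')$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Bihan} F. Bihan, \emph{Descartes' rule of signs for polynomial systems}, arXiv:2610.06435.

\bibitem{BM} P. E. Blanksby and H. L. Montgomery, \emph{Algebraic integers near the unit circle}, Acta Arith. 18 (1971), 355--369.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions}, Ann. Probab. 47 (2019), 2582--2617.

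\bibitem{Dav} H. Davenport, \emph{On a principle of Lipschitz}, J. London Math. Soc. 26 (1951), 179--183.

\bibitem{DNPTV} V. H. Do, H. H. Nguyen, K. H. Phan, T. Tran and V. H. Vu, \emph{The anti-concentration phenomenon with respect to random permutations}, arXiv:2512.21779.

\bibitem{EK} A. Edelman and E. Kostlan, \emph{How many zeros of a random polynomial are real?}, Bull. Amer. Math. Soc. 32 (1995), 1--37.

\bibitem{Esseen} C. G. Esseen, \emph{On the Kolmogorov--Rogozin inequality for the concentration function}, Z. Wahrsch. Verw. Gebiete 5 (1966), 210--216.

\bibitem{GV} A. Gabrielov and N. Vorobjov, \emph{Complexity of computations with Pfaffian and Noetherian functions}, in: Normal Forms, Bifurcations and Finiteness Problems in Differential Equations, Kluwer, 2004, 211--250.

\bibitem{Hoe} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

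\bibitem{Kh} A. G. Khovanskii, \emph{Fewnomials}, Transl. Math. Monographs 88, Amer. Math. Soc., 1991.

\bibitem{KPT} P. Koiran, N. Portier and S. Tavenas, \emph{On the intersection of a sparse curve and a low-degree curve: a polynomial version of the lost theorem}, Discrete Comput. Geom. 53 (2015), 48--63.

\bibitem{Kon} S. V. Konyagin, \emph{On the number of irreducible polynomials with $0,1$ coefficients}, Acta Arith. 88 (1999), 333--350.

\bibitem{Mahler} K. Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. 11 (1964), 257--262.

\bibitem{Polya} G. P\'olya, \emph{On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. 24 (1922), 312--324.

\bibitem{S1} K. S\"oze, \emph{Real zeroes of random polynomials, I. Flip-invariance, Tur\'an's lemma, and the Newton--Hadamard polygon}, arXiv:1601.04850.

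\bibitem{S2} K. S\"oze, \emph{Real zeroes of random polynomials, II. Descartes' rule of signs and anti-concentration on the symmetric group}, arXiv:1601.04858.

\bibitem{TT} J. Tonelli-Cueto and E. Tsigaridas, \emph{Condition-based low-degree approximation of real polynomial systems. I: The zero-dimensional case}, preprint.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
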